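\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ps}{p^\star}
\newcommand{\Dp}{\Delta_{p,g}}
\newcommand{\sg}{\operatorname{Scal}_g}
\newcommand{\ua}{u_\alpha}
\newcommand{\ma}{\mu_\alpha}
\newcommand{\ra}{r_\alpha}
\newcommand{\xa}{x_\alpha}
\newcommand{\da}{d_\alpha}
\newcommand{\ka}{\kappa_\alpha}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title[The critical $p$-Laplace equation on manifolds]{Compactness for the critical $p$-Laplace equation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n$, let $1<p<n$ and $\ps:=np/(n-p)$. We prove a priori bounds for the positive solutions of the \emph{critical $p$-Laplace equation}
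\[
-\diver_g(|\nabla u|^{p-2}\nabla u)+hu^{p-1}=u^{\ps-1}.
\]
If $p>2$, $n\ge 3p-2$ and $\sg>0$, the solutions are uniformly bounded, whatever the bounded potential $h$. This follows from a local estimate whose dimensional range is optimal. If $n<\min\{p^2,3p-2\}$, the solutions are uniformly bounded in $W^{1,p}(M)$ for every metric and every bounded potential. No bound on the energy is assumed.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper establishes compactness for a quasilinear equation of Yamabe type.

Let $(M,g)$ be a smooth connected Riemannian manifold without boundary, of dimension $n\ge2$. Fix $p\in(1,n)$ and let $\ps:=np/(n-p)$ be the critical Sobolev exponent. We study the \emph{critical $p$-Laplace equation}
\begin{equation}\label{E}
\Dp u+hu^{p-1}=u^{\ps-1},\qquad u>0\quad\text{in }M,
\end{equation}
where $\Dp u:=-\diver_g(|\nabla u|^{p-2}\nabla u)$ and $h\in L^\infty(M)$. A \emph{solution} is a positive function of class $C^1$ that satisfies \eqref{E} weakly. On a closed manifold, the operator is \emph{coercive} if $\int_M(|\nabla v|^p+h|v|^p)\,dv_g\ge c\|v\|^p_{W^{1,p}}$ for some $c>0$ and all $v$. We write $\sg$ for the scalar curvature.

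For $p=2$, compactness has been studied extensively since the work of Schoen \cite{Schoen}. Li and Zhu \cite{LiZhu} showed that in dimension $3$ the energy of the solutions is a priori bounded. Druet \cite{Druet04} proved compactness for $n\ge4$ when $h<\frac{n-2}{4(n-1)}\sg$. For the Yamabe equation itself, see Khuri, Marques and Schoen \cite{KMS} and the references there. Some restriction on $h$ is needed: Chen, Wei and Yan \cite{CWY} found solutions of unbounded energy on spheres of dimension $n\geq5$.

For $p\neq2$, existence was studied by Druet \cite{Druet00}, and blow-up under energy assumptions by Saintier \cite{Saintier}. To our knowledge, it has remained open whether the theorems of Li--Zhu and Druet have quasilinear counterparts. One obstacle was the classification of entire solutions of possibly infinite energy, which has recently been completed (Theorem \ref{class} below). The closest results we know build on or accompany that classification and concern $h\equiv0$. They are a sup--inf inequality under $\mathrm{Ric}_g\ge0$ in \cite{Rig}, and Yang's description \cite{Yang} of isolated singularities in $\R^n$. They do not apply to \eqref{E} on a closed manifold, where $h$ must be positive somewhere. The remaining obstacle is that the equation has no conformal invariance, no Green's representation and no superposition principle.

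The main theorem is the following.

\begin{theorem}\label{T1}
Let $(M,g)$ be closed with $\sg>0$, and assume that $p>2$ and $n\ge3p-2$. For every $K>0$ there are $\Lambda>0$ and $\theta\in(0,1)$, depending only on $(M,g)$, $p$ and $K$, such that if $\|h\|_\infty\le K$, then every solution of \eqref{E} satisfies
\[
\|u\|_{C^{1,\theta}(M)}\le\Lambda .
\]
If the operator is coercive, the solutions are also bounded below by a positive constant, and they form a compact subset of $C^1(M)$.
\end{theorem}

In contrast with the case $p=2$, the size of $h$ plays no role. Theorem \ref{T1} comes from a local estimate, which needs neither completeness nor boundary conditions.

\begin{theorem}\label{T2}
Assume one of the following:
\begin{itemize}
\item[(H1)] $p>2$, $n\ge3p-2$ and $\sg>0$ in $M$;
\item[(H2)] $n\ge p^2$, $h$ is continuous and negative in $M$, and either $p<2$ or $g$ is flat.
\end{itemize}
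Then for every compact set $E\subset M$ there is $C$ such that $\sup_Eu\le C$ for every solution of \eqref{E}. Under {\rm(H1)}, the constant depends on $h$ only through an upper bound for $\|h\|_\infty$.
\end{theorem}

The flat case of (H2) contains the Brezis--Nirenberg equation $\Dp u=\lambda u^{p-1}+u^{\ps-1}$, with $\lambda>0$ and $n\ge p^2$, in any domain of $\R^n$. In the complementary dimensions no sign condition is needed to bound the energy.

\begin{theorem}\label{T3}
Let $(M,g)$ be closed, and assume that
\begin{itemize}
\item[(H0)] $n<p^2$, and either $n<3p-2$ or $g$ is flat.
\end{itemize}
For every $K>0$ there is $C$ such that if $\|h\|_\infty\le K$, then every solution of \eqref{E} satisfies
\[
\big(\max_Mu\big)\big(\min_Mu\big)^{p-1}\le C,\qquad \|u\|_{W^{1,p}(M)}\le C .
\]
Moreover, there is $\eps_0>0$ such that all solutions satisfy $u\le1$ when $\|h\|_\infty\le\eps_0$.
\end{theorem}

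Under (H0), we do not identify all the potentials for which blow-up is excluded. The next statement shows that in Theorem \ref{T2} the strict inequalities $\sg>0$ and $h<0$ cannot be relaxed, and that the dimensional ranges cannot be enlarged.

\begin{prop}\label{opt}
In each of the following cases, some geodesic ball carries a sequence of solutions of \eqref{E} whose values at the centre tend to infinity:
\begin{itemize}
\item[(a)] $\R^n$ or $\mathbb H^n$, with $h\equiv0$;
\item[(b)] $\mathbb S^n$, with $h\equiv-1$ and $n<\min\{p^2,3p-2\}$;
\item[(c)] $\R^n$, with $h\equiv-1$ and $n<p^2$.
\end{itemize}
\end{prop}

The strategy comes from the work of Cheikh Ali and Mazumdar \cite{CM} on the Hardy--Sobolev equation. They never decompose a blowing-up sequence into bubbles. Instead they follow a single bubble out to its \emph{radius of influence}, a device that goes back to Druet \cite{Druet04} and Druet--Premoselli \cite{DP}. If this radius shrinks, the rescaled solutions converge to a fundamental solution plus a harmonic remainder. Positivity and the Pohozaev identity give this remainder opposite signs, so it vanishes, and this is a contradiction. They can ignore all other bubbles because their singular weight forbids concentration away from one point.

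Equation \eqref{E} has no such weight, and bubbles may form anywhere. Our substitute is to follow a bubble of essentially maximal height. A lower bubble has a heavier tail, so it cannot approach the ball of influence (Lemma \ref{beyond}). The argument can then be run around one centre, with no selection of concentration points and no analysis of clusters. A barrier replaces Green's representation (Lemma \ref{barrier}), and a sign property of $p$-harmonic functions replaces the linear analysis of the remainder (Lemma \ref{harm}).

Theorem \ref{T2} also gives a full Harnack inequality.

\begin{corollary}\label{cor}
Under {\rm(H1)} or {\rm(H2)}, for every compact set $E\subset M$ there is $C$ such that $\sup_Eu\le C\inf_Eu$ for every solution of \eqref{E}.
\end{corollary}

Section \ref{S2} collects the tools. Section \ref{S3} deduces the results above from Proposition \ref{main}, which is proved in Section \ref{S4}. We pass to subsequences freely. The letters $c$ and $C$ denote positive constants that do not depend on the solution or on the index $\alpha$ of a sequence.

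\section{Preliminaries and notations}\label{S2}

We set
\[
\gamma:=\frac{n-p}{p},\qquad \beta:=\frac{n-p}{p-1},\qquad p':=\frac p{p-1}.
\]
These exponents satisfy
\[
\beta-\gamma=\frac{\gamma}{p-1},\qquad \ps-p=\frac p\gamma,\qquad p(\beta+1)=n+\beta .
\]
Moreover, $\beta\ge2$ if and only if $n\ge3p-2$, and $\beta\ge p$ if and only if $n\ge p^2$. Geodesic balls are written $B_g(y,r)$ and Euclidean balls $B(0,r)$. The Euclidean metric is $\xi$, and $\omega$ is the area of $\mathbb S^{n-1}$. We omit volume and area elements.

The standard \emph{bubble} and its tail are
\[
U(X):=\big(1+b|X|^{p'}\big)^{-\gamma},\qquad \Phi(X):=A|X|^{-\beta},
\]
where $b:=\beta^{-1}n^{-1/(p-1)}$ and $A:=b^{-\gamma}$. Then $\Delta_{p,\xi}U=U^{\ps-1}$, the function $\Phi$ is $p$-harmonic off the origin, $U\le\Phi$, and $U/\Phi\to1$ at infinity. The divergence theorem gives
\begin{equation}\label{flux0}
\int_{\R^n}U^{\ps-1}=\omega(\beta A)^{p-1}.
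\end{equation}
We use the following classification.

\begin{theorem}\label{class}
Let $1<p<n$. Every bounded solution $W>0$ of $\Delta_{p,\xi}W=W^{\ps-1}$ in $\R^n$ has the form $W=\lambda^{-\gamma}U((\cdot-Y)/\lambda)$ for some $\lambda>0$ and $Y\in\R^n$.
\end{theorem}

For solutions of finite energy, see V\'etois \cite{Vetois} and Sciunzi \cite{Sciunzi}. Without that assumption, the theorem was proved in restricted ranges by Catino, Monticelli and Roncoroni \cite{CMR}, and by Ou \cite{Ou} for $p>(n+1)/3$. The full range is a recent result of Zhang (see the account in \cite{Yang}). It is also the Euclidean case of \cite[Theorem 1.1]{Rig}, where boundedness is not required.

\subsection*{Local estimates}
Fix $x_0\in M$ and assume $\|h\|_\infty\le K$. Choose $\rho_0\in(0,1)$ so that $B_g(x_0,4\rho_0)$ is relatively compact and the injectivity radius exceeds $\rho_0$ on $B_g(x_0,2\rho_0)$. We decrease $\rho_0$ once more in Lemma \ref{barrier}. All balls below have their centre in $B_g(x_0,2\rho_0)$ and radius at most $\rho_0$.

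Suppose that a solution satisfies $t^\gamma u\le T$ in $B_g(y,t)$. Then $t^p|u^{\ps-p}-h|\le T^{p/\gamma}+K$ there. The Harnack inequality \cite{Serrin,Trudinger} and the $C^{1,\theta}$ estimates \cite{DiB,Tolksdorf} give
\begin{equation}\label{reg}
\sup_{B_g(y,t/2)}\big(u+t|\nabla u|\big)+t^{1+\theta}[\nabla u]_{C^{0,\theta}(B_g(y,t/2))}\le C(T)\inf_{B_g(y,t/2)}u .
\end{equation}

\subsection*{The Pohozaev identity}
Let $d:=d_g(y,\cdot)$ and $Z:=d\nabla d$. In normal coordinates $X$ at $y$,
\begin{equation}\label{Z}
\begin{gathered}
\nabla Z-g=O(d^2),\qquad (\nabla Z-g)(\nabla d,\cdot)=0,\\
\diver_gZ-n=-\tfrac13\mathrm{Ric}_y(X,X)+O(d^3).
\end{gathered}
\end{equation}
With $\nu$ the outer unit normal, define
\begin{align*}
\mathcal P_s(u)&:=\int_{\partial B_g(y,s)}\Big[s\Big(|\nabla u|^{p-2}(\partial_\nu u)^2-\frac{|\nabla u|^p}p\Big)+\gamma u|\nabla u|^{p-2}\partial_\nu u\Big],\\
Q&:=|\nabla u|^{p-2}(\nabla Z-g)(\nabla u,\nabla u)-(\diver_gZ-n)\Big(\frac{|\nabla u|^p}{p}-\frac{u^{\ps}}{\ps}\Big),\\
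V&:=hu^{p-1}\big(Z(u)+\gamma u\big).
\end{align*}
Note that $Q\equiv0$ when $g$ is flat. Every solution of \eqref{E} satisfies
\begin{equation}\label{poho}
\mathcal P_s(u)+\frac s{\ps}\int_{\partial B_g(y,s)}u^{\ps}=\int_{B_g(y,s)}(Q+V).
\end{equation}
We recall why $C^1$ regularity is enough; compare \cite{DMS}. Let $f:=u^{\ps-1}-hu^{p-1}$. By convexity, $u$ minimizes $v\mapsto\int(|\nabla v|^p/p-fv)$ under compactly supported perturbations. Composing $u$ with the flow of a compactly supported vector field $Y$ and differentiating, we obtain
\[
\int\Big(|\nabla u|^{p-2}\nabla Y(\nabla u,\nabla u)-\frac{|\nabla u|^p}p\diver_gY\Big)=\int f\,Y(u).
\]
Take $Y=\eta(d)Z$, add the equation tested with $\gamma\eta(d)u$, and let $\eta$ tend to the indicator function of $[0,s]$. Integrating $Z(u^{\ps})$ by parts and using $\gamma=n/p-1=n/\ps$ gives \eqref{poho}.

\subsection*{Lower bounds}
Put $\vartheta:=\min\{1,\beta/2\}$.

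\begin{lemma}\label{barrier}
If $\rho_0$ is small enough, the following holds. Let $u$ be a solution with $u\ge m>0$ on $\partial B_g(y,s)$, and let $d:=d_g(y,\cdot)$. Then
\[
u\ge m\Big(\frac sd\Big)^{\beta}\Big(1-\Big(\frac d{\rho_0}\Big)^{\vartheta}\Big)\qquad\text{for }s\le d\le\rho_0 .
\]
\end{lemma}

\begin{proof}
Let $\phi:=d^{-\beta}(1-(d/\rho_0)^\vartheta)$. Then $-\phi'=\beta d^{-\beta-1}\psi$, where
\[
\psi:=1-(1-\vartheta/\beta)(d/\rho_0)^\vartheta\in[\vartheta/\beta,1].
\]
Since $(\beta+1)(p-1)=n-1$ and $\diver_g\nabla d=(n-1)/d+O(d)$, we have
\begin{align*}
\Dp\phi+K\phi^{p-1}&=\beta^{p-1}d^{1-n}\big((\psi^{p-1})'+O(d)\big)+K\phi^{p-1}\\
&\le d^{-n}\big(-c(d/\rho_0)^\vartheta+C(d^2+d^p)\big),
\end{align*}
with $c$ and $C$ independent of $\rho_0$. As $d^2+d^p\le2\rho_0(d/\rho_0)^\vartheta$, the right-hand side is negative when $\rho_0$ is small. On the other hand, $\Dp u+Ku^{p-1}\ge0$, and $u\ge ms^\beta\phi$ on the boundary of the annulus. The weak comparison principle concludes the proof.
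\end{proof}

Write $\ell(y):=u(y)^{-1/\gamma}$. The next lemma says that every point where $u$ is large produces a tail. It uses the doubling argument of \cite{PQS}.

\begin{lemma}\label{tail}
There is $c_0>0$ with the following property. If $u$ is a solution, $y\in B_g(x_0,\rho_0)$ and $\ell(y)\le\rho_0/4$, then there is a point $z$ with $d_g(y,z)\le2\ell(y)$ and $u(z)\ge u(y)$ such that
\[
u(x)\ge c_0\,u(z)^{-\frac1{p-1}}\big(\ell(z)+d_g(z,x)\big)^{-\beta}\qquad\text{for all }x\in B_g(z,\rho_0/2).
\]
\end{lemma}

\begin{proof}
Start from $z_0:=y$. If $B_g(z_j,\ell(z_j))$ contains a point where $u>2^\gamma u(z_j)$, call that point $z_{j+1}$. Then $\ell(z_{j+1})<\ell(z_j)/2$. All these points lie in $B_g(y,2\ell(y))$, where $u$ is bounded, so the process stops at some point $z$.

By \eqref{reg}, $u\ge cu(z)$ on the closure of $B_g(z,\ell(z)/2)$. Apply Lemma \ref{barrier} with $s=\ell(z)/2$, and note that $u(z)\ell(z)^\beta=u(z)^{-1/(p-1)}$.
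\end{proof}

\subsection*{Singular $p$-harmonic functions}
In the next lemma, $\mathcal P_s$ refers to Euclidean spheres centred at $0$.

\begin{lemma}\label{harm}
Let $1<R\le\infty$. Let $w\in C^1$ be $p$-harmonic in $B(0,R)\setminus\{0\}$, with
\begin{equation}\label{hyp}
\Phi\le w\le C\Phi,\qquad -\int_{\partial B(0,1)}|\nabla w|^{p-2}\partial_\nu w=\omega(\beta A)^{p-1}.
\end{equation}
If $R=\infty$, then $w\equiv\Phi$. In general, either $w\equiv\Phi$, or $\mathcal P_s(w)<0$ for some $s\in(0,1)$.
\end{lemma}

\begin{proof}
Since $|X|^\beta w$ lies between two positive constants, the theorem of Kichenassamy and V\'eron \cite[Theorem 1.1]{KV} gives $A'>0$ such that $H:=w-A'|X|^{-\beta}$ satisfies
\begin{equation}\label{KV}
|H|+|X||\nabla H|=o(|X|^{-\beta})\qquad\text{as }X\to0 .
\end{equation}
The flux in \eqref{hyp} is the same through every sphere centred at $0$. Hence $A'=A$ and $H\ge0$.

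Let $T<R$. Compare $w$ with the $p$-harmonic functions $(1\pm\eps)\Phi+\text{const}$ on $B(0,T)\setminus B(0,s)$, and let first $s\to0$ and then $\eps\to0$. This gives
\begin{equation}\label{maxH}
\min_{|X|=T}H\le H\le\max_{|X|=T}H\qquad\text{in }B(0,T)\setminus\{0\}.
\end{equation}
If $R=\infty$, letting $T\to\infty$ shows that $H\equiv0$.

Assume now that $H\not\equiv0$. Let $a(\zeta):=|\zeta|^{p-2}\zeta$. On any open set where $|\nabla H|\le|\nabla\Phi|/2$, we have
\begin{equation}\label{lin}
\diver(\mathcal A\nabla H)=0,\qquad \mathcal A:=\int_0^1Da(\nabla\Phi+t\nabla H)\,dt,
\end{equation}
and the eigenvalues of $\mathcal A$ are comparable to $|\nabla\Phi|^{p-2}$. At a zero of $H$ we have $\nabla H=0$, so \eqref{lin} holds nearby. By the strong maximum principle, the zero set of $H$ is open, and therefore empty. By \eqref{maxH}, $m\le H\le C$ in $B(0,1)\setminus\{0\}$ for some $m>0$.

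By \eqref{KV}, equation \eqref{lin} also holds near $0$. Caccioppoli's inequality gives $\int_{\sigma<|X|<2\sigma}|\nabla H|^2\le C\sigma^{n-2}$ for small $\sigma$. So there are radii $s\to0$ for which
\begin{equation}\label{cacc}
\int_{\partial B(0,s)}|\nabla H|^2\le Cs^{n-3}.
\end{equation}
On such a sphere, let $\tau:=|\nabla\Phi|=\beta\Phi/s$. Then $F:=\omega s^{n-1}\tau^{p-1}=\omega(\beta A)^{p-1}$ does not depend on $s$. Taylor's formula gives
\begin{align*}
|\nabla w|^{p-2}\partial_\nu w&=-\tau^{p-1}+(p-1)\tau^{p-2}\partial_\nu H+O(\tau^{p-3}|\nabla H|^2),\\
|\nabla w|^{p-2}(\partial_\nu w)^2-\frac{|\nabla w|^p}p&=\frac{p-1}p\tau^p-(p-1)\tau^{p-1}\partial_\nu H+O(\tau^{p-2}|\nabla H|^2).
\end{align*}
The first line integrates to $-F$ over the sphere, so $\int\partial_\nu H=O(\tau^{-1}\int|\nabla H|^2)$. By \eqref{cacc}, $s\tau^{p-2}\int|\nabla H|^2=O(s^\beta)$. Writing $w=\Phi+H$ in the last term of $\mathcal P_s(w)$, we get
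\[
\mathcal P_s(w)=\frac{p-1}ps\tau F-\gamma\Phi F+\gamma\int_{\partial B(0,s)}H|\nabla w|^{p-2}\partial_\nu w+O(s^\beta).
\]
The first two terms cancel, because $(p-1)\beta/p=\gamma$. By \eqref{KV}, $|\nabla w|^{p-2}\partial_\nu w=-(1+o(1))\tau^{p-1}$. Hence $\mathcal P_s(w)\le-\gamma mF+o(1)$, which is negative for small $s$.
\end{proof}

\section{Proof of main results}\label{S3}

The theorems follow from Proposition \ref{main} through a sup--inf inequality. Set $R_0:=\rho_0/8$.

\begin{lemma}\label{supinf}
Assume {\rm(H0)}, {\rm(H1)} or {\rm(H2)}. Then every solution satisfies
\[
\Big(\sup_{B_g(x_0,R_0)}u\Big)\Big(\inf_{B_g(x_0,2R_0)}u\Big)^{p-1}\le C .
\]
Under {\rm(H0)} or {\rm(H1)}, the constant is uniform for $\|h\|_\infty\le K$.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c^\infty(B_g(x_0,2R_0))$ be nonzero. Testing \eqref{E} with $\varphi^pu^{1-p}$ and using Young's inequality gives
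\[
\int\varphi^pu^{\ps-p}\le\int(|\nabla\varphi|^p+K\varphi^p).
\]
So the infimum in the statement is bounded.

Suppose that the inequality fails along a sequence $(\ua)$, and let $m_\alpha$ be the corresponding infima. Let $y_\alpha$ maximize $(2R_0-d_g(x_0,\cdot))^{n-p}\ua$ over the closure of $B_g(x_0,2R_0)$, and put $\rho_\alpha:=R_0-d_g(x_0,y_\alpha)/2$. Then
\[
\ua\le2^{n-p}\ua(y_\alpha)\ \text{ in }B_g(y_\alpha,\rho_\alpha),\qquad \rho_\alpha^{n-p}\ua(y_\alpha)\,m_\alpha^{p-1}\to\infty .
\]
Since $m_\alpha\le C$, $\rho_\alpha\le1$ and $\gamma<n-p$, we also have $\rho_\alpha^\gamma\ua(y_\alpha)\to\infty$. This contradicts Proposition \ref{main}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If the theorem fails, there are solutions $\ua$ and points of $E$ at which $\ua\to\infty$. We may assume that these points converge, and we call the limit $x_0$. Lemma \ref{tail} gives points $z_\alpha\to x_0$ with $\ua(z_\alpha)\to\infty$ and
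\[
\inf_{B_g(x_0,2R_0)}\ua\ge c\,\ua(z_\alpha)^{-\frac1{p-1}} .
\]
By Lemma \ref{supinf}, $\ua\le C\ua(z_\alpha)$ in $B_g(x_0,R_0)$. Thus Proposition \ref{main} applies with $y_\alpha=z_\alpha$ and $\rho_\alpha=R_0/2$. This contradicts its conclusion (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} and Theorem \ref{T1}]
By Theorem \ref{T2}, the solutions are locally uniformly bounded. Applying \eqref{reg} along chains of balls gives the corollary. When $M$ is closed, it also gives the $C^{1,\theta}$ bound.

If the operator is coercive, testing \eqref{E} with $u$ and using the Sobolev inequality gives $\|u\|_{\ps}^{\ps}\ge c\|u\|_{\ps}^p$. Hence $\max_Mu\ge c$, and the corollary gives the lower bound. Compactness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The first inequality follows from Lemma \ref{supinf} and a finite covering of $M$. Since $\Dp u+Ku^{p-1}\ge0$, the weak Harnack inequality \cite{Trudinger}, applied along chains of balls, gives $\int_Mu^{p-1}\le C(\min_Mu)^{p-1}$. Integrating \eqref{E} over $M$, we obtain
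\begin{equation}\label{int}
\int_Mu^{\ps-1}=\int_Mhu^{p-1}\le C\|h\|_\infty\big(\max_Mu\big)^{-1}.
\end{equation}
Hence $\int_Mu^{\ps}\le C$. Testing \eqref{E} with $u$ then bounds $\|u\|_{W^{1,p}}$.

Finally, take $K=1$ and suppose that $u(y)=\max_Mu\ge1$. By \eqref{reg}, $u\ge cu(y)$ on $B_g(y,c\ell(y))$. Therefore
\[
\int_Mu^{\ps-1}\ge c\,\ell(y)^nu(y)^{\ps-1}=c\,u(y)^{-1},
\]
and \eqref{int} gives $\|h\|_\infty\ge c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
For $\R^n$ and $h\equiv0$, take the rescalings of $U$. The other cases are ODE arguments of a classical type; compare \cite{Egnell,MS}.

Let $u=u(d)$ solve the radial initial value problem with $u'(0)=0$ and an arbitrary value $u(0)>0$. Since $h\le0$, it decreases as long as it is positive. Suppose that it first vanishes at $d=\rho$, and write $D:=B_g(x_0,\rho)$. The left-hand side of \eqref{poho} at $s=\rho$ equals
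\[
\frac{p-1}p\,\rho\,|\partial D|\,|u'(\rho)|^p>0.
\]
For any increasing function $\chi=\chi(d)\ge0$, testing the equation with $\chi u$ gives
\begin{equation}\label{chi}
\int_D\chi u^{\ps}\le\int_D\chi|\nabla u|^p .
\end{equation}

In $\mathbb H^n$ with $h\equiv0$, take $\chi:=\diver_gZ-n=(n-1)(d\coth d-1)$. By \eqref{chi}, the right-hand side of \eqref{poho} is negative. So $u$ never vanishes.

In cases (b) and (c), assume $\rho\le1$. The flux $|\partial B_g(x_0,d)||u'(d)|^{p-1}$ is increasing. Let $J$ be its value at $\rho$. Then
\[
u+d|u'|\le CJ^{\frac1{p-1}}d^{-\beta}\qquad\text{in }D.
\]
The left-hand side of \eqref{poho} is at least $cJ^{p'}\rho^{-\beta}$. Since $\beta<p$, we have $\int_D|V|\le CJ^{p'}\rho^{p-\beta}$. In case (c), $Q\equiv0$. In case (b) we have $\beta<2$, and \eqref{chi} with $\chi=d^2$ gives $\int_D|Q|\le CJ^{p'}\rho^{2-\beta}$. Thus $c\le\rho^p+\rho^2$, and $\rho$ is bounded below independently of $u(0)$.
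\end{proof}

\section{Controlling the blow-up}\label{S4}

It remains to prove the following statement about a point of essentially maximal height.

\begin{prop}\label{main}
Assume {\rm(H0)}, {\rm(H1)} or {\rm(H2)}. Let $\ua$ solve \eqref{E} with potential $h_\alpha$, where $\|h_\alpha\|_\infty\le K$, and $h_\alpha=h$ in case {\rm(H2)}. Suppose that $y_\alpha\in B_g(x_0,\rho_0/2)$, $\rho_\alpha\in(0,\rho_0/2]$ and $L\ge1$ satisfy
\begin{equation}\label{high}
\ua\le L\,\ua(y_\alpha)\ \text{ in }B_g(y_\alpha,\rho_\alpha),\qquad \rho_\alpha^\gamma\,\ua(y_\alpha)\to\infty .
\end{equation}
Then, along a subsequence:
\begin{itemize}
\item[(i)] $\ua(y_\alpha)\big(\inf_{B_g(y_\alpha,\rho_\alpha)}\ua\big)^{p-1}\le C\rho_\alpha^{p-n}$;
\item[(ii)] under {\rm(H1)} or {\rm(H2)}, $\rho_\alpha\to0$.
\end{itemize}
\end{prop}

These hypotheses are in force throughout the section. We first extract a bubble.

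\begin{lemma}\label{bubble}
There are points $\xa\to x_\infty$ and scales $\ma=o(\rho_\alpha)$ such that $d_g(\xa,y_\alpha)=O(\ma)$, $\ua(y_\alpha)\le\ma^{-\gamma}$ and
\begin{equation}\label{conv}
\ma^\gamma\,\ua\big(\exp_{\xa}(\ma\,\cdot)\big)\to U\qquad\text{in }C^1_{\rm loc}(\R^n).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_\alpha:=\ua(y_\alpha)^{-1/\gamma}$, so that $\ell_\alpha=o(\rho_\alpha)$. By \eqref{high} and \eqref{reg}, the functions $\ell_\alpha^\gamma\ua(\exp_{y_\alpha}(\ell_\alpha\cdot))$ converge in $C^1_{\rm loc}(\R^n)$ to a function $W$. It satisfies $0<W\le L$, $W(0)=1$ and $\Delta_{p,\xi}W=W^{\ps-1}$.

By Theorem \ref{class}, $W=\lambda^{-\gamma}U((\cdot-Y)/\lambda)$, and $W(0)=1$ forces $\lambda\le1$. Take $\xa:=\exp_{y_\alpha}(\ell_\alpha Y)$ and $\ma:=\lambda\ell_\alpha$.
\end{proof}

Write $\da:=d_g(\xa,\cdot)$, and let
\[
U_\alpha:=\ma^{-\gamma}\big(1+b(\da/\ma)^{p'}\big)^{-\gamma},\qquad \Phi_\alpha:=A\ma^{\beta-\gamma}\da^{-\beta}.
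\]
Then $U_\alpha\le\Phi_\alpha$. For large $\alpha$, \eqref{high} and Lemma \ref{bubble} give
\begin{equation}\label{top}
\ua\le L\ma^{-\gamma}\qquad\text{in }B_g(\xa,\rho_\alpha/2).
\end{equation}
Define the \emph{radius of influence} by
\[
\ra:=\sup\big\{r\le\rho_\alpha/4:\ \ua\le2U_\alpha\text{ in }B_g(\xa,r)\big\}.
\]
By \eqref{conv}, $\ra/\ma\to\infty$. The next lemma shows that no other bubble lies close to the ball of influence. It is the only place where \eqref{top} is used.

\begin{lemma}\label{beyond}
There is $\delta>0$ such that, for large $\alpha$,
\begin{equation}\label{control}
\ua+(\ma+\da)|\nabla\ua|\le CU_\alpha\qquad\text{in }B_g(\xa,(1+2\delta)\ra).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1/8)$ so small that
\begin{equation}\label{delta}
c_0L^{-\frac1{p-1}}(4\delta)^{-\beta}>2A,
\end{equation}
where $c_0$ is the constant of Lemma \ref{tail}. We claim that
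\begin{equation}\label{weak}
(\ma+\da)^\gamma\ua\le C\qquad\text{in }B_g(\xa,(1+3\delta)\ra).
\end{equation}
This holds for $\da\le\ra$, where $\ua\le2U_\alpha$. If the claim fails, there are points $\eta_\alpha$ with
\[
\ra<\da(\eta_\alpha)<(1+3\delta)\ra,\qquad \ra^\gamma\ua(\eta_\alpha)\to\infty.
\]
Let $z_\alpha$ be the point given by Lemma \ref{tail} for $y=\eta_\alpha$. Then $d_g(z_\alpha,\eta_\alpha)+\ell(z_\alpha)=o(\ra)$. In particular $z_\alpha\in B_g(\xa,\rho_\alpha/2)$, so $\ua(z_\alpha)\le L\ma^{-\gamma}$ by \eqref{top}.

Let $\zeta_\alpha$ be the point with $\da(\zeta_\alpha)=\ra$ on the minimizing geodesic from $\xa$ to $\eta_\alpha$. For large $\alpha$ we have $\ell(z_\alpha)+d_g(z_\alpha,\zeta_\alpha)\le4\delta\ra$. Hence
\[
2A\ma^{\beta-\gamma}\ra^{-\beta}\ge\ua(\zeta_\alpha)\ge c_0L^{-\frac1{p-1}}\ma^{\beta-\gamma}(4\delta\ra)^{-\beta}.
\]
This contradicts \eqref{delta} and proves \eqref{weak}.

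By \eqref{weak}, we may apply \eqref{reg} on balls of radius comparable to $\delta(\ma+\da)$. This gives $(\ma+\da)|\nabla\ua|\le C\ua$ in $B_g(\xa,(1+2\delta)\ra)$. Integrating this bound along radial geodesics from the sphere $\{\da=\ra\}$ gives $\ua\le CU_\alpha$ in the same ball.
\end{proof}

We next describe $\ua$ at the scales between $\ma$ and $\ra$. For $s_\alpha>0$, set
\[
w_\alpha(X):=\ma^{\gamma-\beta}s_\alpha^\beta\,\ua\big(\exp_{\xa}(s_\alpha X)\big).
\]

\begin{lemma}\label{neck}
Assume that $s_\alpha\to0$ and $s_\alpha/\ma\to\infty$.
\begin{itemize}
\item[(a)] If $s_\alpha=\ra$, then $w_\alpha$ converges in $C^1_{\rm loc}(B(0,1+2\delta)\setminus\{0\})$ to a $p$-harmonic function $w$ that satisfies \eqref{hyp}.
\item[(b)] If $s_\alpha=o(\ra)$, then $w_\alpha\to\Phi$ in $C^1_{\rm loc}(\R^n\setminus\{0\})$.
\end{itemize}
Consequently, for every $\eps>0$ there is $T>1$ such that, for large $\alpha$,
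\begin{equation}\label{neckest}
|\ua-\Phi_\alpha|+\da|\nabla(\ua-\Phi_\alpha)|\le\eps\Phi_\alpha\qquad\text{when }T\ma\le\da\le\ra/T .
\end{equation}
\end{lemma}

\begin{proof}
For the rescaled metrics $g_\alpha\to\xi$, we have
\[
\Delta_{p,g_\alpha}w_\alpha+s_\alpha^p\,h_\alpha(\exp_{\xa}(s_\alpha\cdot))\,w_\alpha^{p-1}=(\ma/s_\alpha)^{p'}w_\alpha^{\ps-1}.
\]
By \eqref{control} and \eqref{reg}, $w_\alpha$ converges in $C^1_{\rm loc}$, on the stated domain, to a $p$-harmonic function $w\le C\Phi$.

For the lower bound, fix $T>0$. By \eqref{conv}, $\ua\ge(1-o(1))\ma^{-\gamma}U(T)$ on $\{\da=T\ma\}$, where $U(T)$ is the value of $U$ at radius $T$. Since $s_\alpha\to0$, Lemma \ref{barrier} gives $w\ge T^\beta U(T)|X|^{-\beta}$. Letting $T\to\infty$, we obtain $w\ge\Phi$.

For the flux, integrate the equation over $B_g(\xa,s_\alpha)$:
\[
-\ma^{-\gamma}\int_{\partial B_g(\xa,s_\alpha)}|\nabla\ua|^{p-2}\partial_\nu\ua=\ma^{-\gamma}\int_{B_g(\xa,s_\alpha)}\big(\ua^{\ps-1}-h_\alpha\ua^{p-1}\big).
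\]
The left-hand side tends to the flux in \eqref{hyp}. By \eqref{conv}, \eqref{control} and dominated convergence, the first term on the right tends to $\int_{\R^n}U^{\ps-1}$. The second term is $O(s_\alpha^p)$, because $\ua^{p-1}\le C\ma^\gamma\da^{p-n}$. In view of \eqref{flux0}, $w$ satisfies \eqref{hyp}. This proves (a), and (b) follows from Lemma \ref{harm} with $R=\infty$.

If \eqref{neckest} failed for every $T$, it would fail along a subsequence at points with $\da/\ma\to\infty$ and $\da/\ra\to0$. Taking these distances as $s_\alpha$ contradicts (b).
\end{proof}

We now estimate the right-hand side of \eqref{poho}. Let $Q_\alpha$ and $V_\alpha$ be the integrands associated with $\ua$ and the centre $\xa$. Put
\[
\Theta_q(T):=\int_0^T(1+t)^{q-\beta-1}\,dt .
\]
As $T\to\infty$, this is comparable to $1$, $\ln T$ or $T^{q-\beta}$, according as $q<\beta$, $q=\beta$ or $q>\beta$.

\begin{lemma}\label{rhs}
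Let $\ka\le\ra$ with $\ka/\ma\to\infty$, and set $\mathcal R_\alpha:=\int_{B_g(\xa,\ka)}(Q_\alpha+V_\alpha)$.
\begin{itemize}
\item[(a)] Under {\rm(H0)}, $|\mathcal R_\alpha|\le C\ka(\ma/\ka)^\beta$.
\item[(b)] Let $q:=2$ under {\rm(H1)} and $q:=p$ under {\rm(H2)}. Then $q\le\beta$, and for large $\alpha$,
\[
\mathcal R_\alpha\ge c\,\ma^q\,\Theta_q(\ka/\ma).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Z} and \eqref{control},
\begin{equation}\label{dom}
|Q_\alpha|\le C\da^2\ma^{-n}\Big(1+\frac\da\ma\Big)^{-n-\beta},\qquad |V_\alpha|\le C\ma^{p-n}\Big(1+\frac\da\ma\Big)^{p-n-\beta}.
\end{equation}
Integrating over $B_g(\xa,\ka)$, we get
\[
\int|Q_\alpha|\le C\ma^2\,\Theta_2(\ka/\ma),\qquad \int|V_\alpha|\le C\ma^p\,\Theta_p(\ka/\ma).
\]
Under (H0) we have $\beta<p$, and either $\beta<2$ or $Q_\alpha\equiv0$. Since $\ka\le1$, this gives (a).

For (b), let $\tilde q>q$. The quantity $\ma^{\tilde q}\Theta_{\tilde q}(\ka/\ma)$ is $O(\ma^{\tilde q}|\ln\ma|)$ if $\tilde q\le\beta$, and $O(\ma^\beta)$ if $\tilde q>\beta$. In both cases it is $o(\ma^q\Theta_q(\ka/\ma))$. So $V_\alpha$ is negligible under (H1), while $Q_\alpha$ is negligible or zero under (H2). We estimate the remaining term in four cases.

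\smallskip\noindent\emph{Case 1: {\rm(H1)} with $\beta>2$.}
We use \eqref{conv}, \eqref{dom} and dominated convergence. The first term of $Q_\alpha$ disappears in the limit, by \eqref{Z} and because $U$ is radial. The mean of $\mathrm{Ric}(X,X)$ over a sphere is $\sg|X|^2/n$. Hence
\[
\ma^{-2}\int Q_\alpha\to\frac{\sg(x_\infty)}{3n}\int_{\R^n}|X|^2\Big(\frac{|\nabla U|^p}p-\frac{U^{\ps}}{\ps}\Big).
\]
Test the equation of $U$ with $|X|^2U$. There is no boundary term at infinity, since $\beta>2$. As $U$ is radially decreasing, we obtain $\int|X|^2U^{\ps}<\int|X|^2|\nabla U|^p$. Since $p<\ps$, the limit above is positive.

\smallskip\noindent\emph{Case 2: {\rm(H1)} with $\beta=2$.}
Let $\eps>0$. By \eqref{Z} and \eqref{neckest}, if $T$ is large, then for large $\alpha$ and all $t\in[T\ma,\ka/T]$,
\[
\int_{\{\da=t\}}Q_\alpha\ge\frac{\ma^2}t\Big(\frac{\omega(\beta A)^p}{3np}\sg(x_\infty)-\eps\Big).
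\]
By \eqref{dom}, the remaining radii contribute at most $C(T)\ma^2$ in absolute value. Choosing $\eps$ small gives $\int Q_\alpha\ge c\ma^2\ln(\ka/\ma)$.

\smallskip\noindent\emph{Case 3: {\rm(H2)} with $\beta>p$.}
By dominated convergence and the continuity of $h$,
\[
\ma^{-p}\int V_\alpha\to h(x_\infty)\int_{\R^n}U^{p-1}(X\cdot\nabla U+\gamma U)=-h(x_\infty)\int_{\R^n}U^p>0 .
\]

\smallskip\noindent\emph{Case 4: {\rm(H2)} with $\beta=p$.}
As in Case 2, for $t\in[T\ma,\ka/T]$ we have
\[
\int_{\{\da=t\}}V_\alpha\ge\frac{\ma^p}t\Big(\omega A^p(\beta-\gamma)|h(x_\infty)|-\eps\Big),
\]
and the remaining radii contribute at most $C(T)\ma^p$ in absolute value. Hence $\int V_\alpha\ge c\ma^p\ln(\ka/\ma)$.
\end{proof}

The following is the central step.

\begin{prop}\label{radius}
We have $\liminf_{\alpha\to\infty}\ra/\rho_\alpha>0$.
\end{prop}

\begin{proof}
Suppose that $\ra/\rho_\alpha\to0$. Then $\ra\to0$ and $\ra<\rho_\alpha/4$. By the definition of $\ra$, we have $\ua=2U_\alpha$ at some point of the sphere $\{\da=\ra\}$.

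Let $w$ be the limit given by Lemma \ref{neck}(a). The convergence holds in a neighbourhood of the unit sphere, so $w=2\Phi$ at some point of that sphere. In particular $w\not\equiv\Phi$, and Lemma \ref{harm} gives $s\in(0,1)$ with $\mathcal P_s(w)<0$.

Apply \eqref{poho} on $B_g(\xa,s\ra)$. By scaling and by \eqref{control},
\begin{gather*}
\mathcal P_{s\ra}(\ua)=\Big(\frac\ma\ra\Big)^\beta\big(\mathcal P_s(w)+o(1)\big),\\
s\ra\int_{\{\da=s\ra\}}\ua^{\ps}=O\Big(\Big(\frac\ma\ra\Big)^{\beta+p'}\Big).
\end{gather*}
By Lemma \ref{rhs} with $\ka=s\ra\to0$, the right-hand side of \eqref{poho} is either $o((\ma/\ra)^\beta)$ or positive. In both cases $\mathcal P_s(w)\ge0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Proposition \ref{radius}, $\ra\ge c\rho_\alpha$. The sphere $\{\da=\ra\}$ lies in $B_g(y_\alpha,\rho_\alpha)$, and on it
\[
\ua^{p-1}\le(2\Phi_\alpha)^{p-1}\le C\ma^\gamma\rho_\alpha^{p-n}.
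\]
Since $\ua(y_\alpha)\le\ma^{-\gamma}$, this proves (i).

For (ii), suppose that $\rho_\alpha\ge c$, so that $\ra\ge c$. Apply \eqref{poho} on $B_g(\xa,\ra)$. By \eqref{control}, the left-hand side is $O(\ma^\beta)$. Lemma \ref{rhs}(b) then gives
\[
\Theta_q(\ra/\ma)\le C\ma^{\beta-q}.
\]
If $\beta>q$, the right-hand side tends to $0$ while the left-hand side stays bounded below. If $\beta=q$, the right-hand side is constant while the left-hand side tends to infinity. Both are impossible, so $\rho_\alpha\to0$.
\end{proof}

\end{document}
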